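\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bb}{\mathsf b}
\newcommand{\ww}{\mathsf w}
\newcommand{\NP}{\mathsf N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\bC}{\mathbf C}
\newcommand{\Venv}{V^{\mathrm{env}}}
\newcommand{\Vth}{V^{\mathrm{th}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\cof}{cof}
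\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Super-roughness of domino shuffling with periodic Gamma weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the dimer model with independent Gamma edge weights of Duits and Van Peski, with the weights repeated over the plane with a large period $L$. Our results hold at every temperature.

First, stationary shuffling is super-rough: the mean height at a face fluctuates around its linear growth with variance at least $A\log^2L$. The constant $A>0$ is explicit in terms of the surface tension and agrees with the two-loop prediction for the Cardy--Ostlund model.

Second, we find the exact leading order of the mean thermal variance of the height, which counts double-dimer loops. It is logarithmic, with a constant strictly smaller than for uniform weights.

Both results come from an explicit description of Gamma weights in the action-angle variables of the dimer integrable system. For the first result we do not prove a matching upper bound, or the version for two faces at equal times.
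\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Duits and Van Peski \cite{DVP} discovered that independent Gamma edge weights stay independent under domino shuffling, and used this to analyze the free energy and the turning points of the Aztec diamond. The physics predictions behind their model concern the height function in the bulk, and these were left open. We prove two statements about the bulk, both at every temperature:
\begin{enumerate}
\item The height fluctuations caused by the disorder have variance at least a constant times the \emph{square} of the logarithm of the system size.
\item The thermal fluctuations are logarithmic, with a computable constant that is strictly smaller than for uniform weights.
\end{enumerate}
We use periodic weights, with the period in the role of the system size. In the first statement the height is observed along the shuffling dynamics. Remark~\ref{rmk:open} explains what this leaves open.

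\begin{defi}
Fix $\alpha,\beta>0$ and $L\ge2$. Take black vertices $\bb_{i,j}$ and white vertices $\ww_{i,j}$, for $(i,j)\in\Z^2$. Join $\bb_{i,j}$ to $\ww_{i,j}$ with weight $a_{i,j}$, to $\ww_{i,j+1}$ with weight $b_{i,j}$, and to $\ww_{i-1,j}$ and $\ww_{i-1,j+1}$ with weight $1$. In the \emph{$L$-periodic Gamma model}, the weights
\[
a_{i,j}\sim\Gamma(\alpha,1),\qquad b_{i,j}\sim\Gamma(\beta,1),\qquad 1\le i,j\le L,
\]
are independent, and are extended with period $L$ in both indices.
\end{defi}

This is the square lattice, weighted as in \cite{DVP}. Multiplying $\alpha$ and $\beta$ by a common factor changes the temperature.

\subsection{History and physical motivation}

Cardy and Ostlund \cite{CO} predicted a glass phase for the planar XY model in a random field. Toner and DiVincenzo \cite{TD} placed crystal surfaces on a disordered substrate in the same class. In the glass phase the variance of the height at scale $r$ should have two parts. The thermal part grows like $\log r$, with a coefficient equal to $T/T_c$ times its critical value. The part due to the disorder grows like $\log^2r$, and this is called \emph{super-roughness}. For differences of $2\pi$ times the height, Ristivojevic, Le Doussal and Wiese \cite{RLW} predicted the coefficient
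\begin{equation}\label{eq:RG}
2\tau^2-2\tau^3+O(\tau^4),\qquad \tau=1-T/T_c .
\end{equation}
Simulations by Zeng, Leath and Hwa \cite{ZLH} and by Perret et al.\ \cite{PRLSW} indicate that dimers with independent weights are in this phase at all temperatures. We know of no published proof of either asymptotic for such a model. The rigorous results of \cite{BPZ,MT} concern layered disorder, which behaves differently.

Our tools come from the spectral theory of periodic dimers \cite{KOS,KO,GK,Fock,BCdT}. Berggren and Nicoletti \cite{BN} showed that theta functions of the spectral curve govern height fluctuations when the period is fixed. Reading a product measure as a Gibbs ensemble of an integrable system is familiar from the Toda chain \cite{Spo}. Computing a second moment over a Jacobian in terms of divisors has a tropical precedent in the work of de Jong and Shokrieh \cite{dJS}.

\subsection{Heights under shuffling}

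The height function $h$ of a matching changes by $1_{\{e\text{ is present}\}}-\frac14$ when an edge $e$ is crossed with its black endpoint on the left. Ergodic Gibbs measures are indexed by their slope, a point of the Newton polygon $\NP=[0,L]^2$. Let $\sigma:\NP\to\R$ be the surface tension per fundamental domain, and let $\Lambda=\{1,\dots,L-1\}^2$. Almost surely every $s\in\Lambda$ is a gas phase.

Write $D(s,r)$ for the disc of radius $r$ about $s$, and put $r_1=L/\log L$. The \emph{stiffness} $\rho=\rho(s)>0$ is defined by
\begin{equation}\label{eq:rho}
\rho^2=\frac{|\partial\sigma(D(s,r_1))|}{|D(s,r_1)|}.
\end{equation}
Thus $\rho^2$ is a local average of $\det D^2\sigma$. For uniform weights $\rho=\pi$.

A step of shuffling applies the spider move at all faces of one checkerboard class, and the two classes alternate. Faces which are not renewed keep their heights. The Gibbs measure of slope $s$ is carried to the Gibbs measure of the same slope for the new weights \cite{CT}. By the argument of \cite[Section 3]{DVP}, the law of the weights is stationary.

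Fix the weights, start from the Gibbs measure of slope $s\in\Lambda$, and let $h_n$ be the height after $n$ steps. Write $\langle\cdot\rangle$ for expectation with the weights fixed. For a face $f$, let $f_k$ be its translate by $k$ vertical periods, and set
\[
\delta_m=\langle h_{2Lm}(f)-h_0(f)\rangle,\qquad
v_m=\tfrac12\lim_{k\to\infty}\Var\big(h_{2Lm}(f_k)-h_{2Lm}(f)\big).
\]
The variance is also taken with the weights fixed.

\begin{prop}\label{prop:exist}
Almost surely, for every $s\in\Lambda$ there is a speed $c_s$ such that $\delta_m-c_sm$ is bounded. The limits
\[
\Venv=\lim_{n\to\infty}\frac1{2n^2}\sum_{m,m'=1}^n\big(\delta_m-\delta_{m'}-c_s(m-m')\big)^2,
\qquad
\Vth=\lim_{n\to\infty}\frac1n\sum_{m=1}^nv_m
\]
exist and do not depend on $f$.
\end{prop}

So $\Venv$ is the variance over time of the mean height at a face, after removing its linear growth. The quantity $\Vth$ is the average thermal variance of the height at a face.

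\subsection{Super-roughness at every temperature}

In the next two theorems $\kappa\in(0,\frac12)$ is fixed and $U=[\kappa L,(1-\kappa)L]^2$. The slope $s$ is uniform in $\Lambda\cap U$ and independent of the weights.

\begin{thm}\label{thm:rough}
For all $\alpha,\beta>0$ there is $c=c(\alpha,\beta,\kappa)>0$ with the following property. For every $\epsilon>0$, with probability tending to $1$ as $L\to\infty$, we have $\rho\ge\pi+c$ and
\[
\Venv\ \ge\ \left[\frac1{16\pi^2}\Big(1-\frac{\pi^2}{\rho^2}\Big)^2-\epsilon\right]\log^2L .
\]
\end{thm}

\subsection{Thermal fluctuations and double-dimer loops}

\begin{thm}\label{thm:thermal}
For all $\alpha,\beta>0$, the stiffness $\rho$ is tight as $L\to\infty$, and
\[
\frac{\Vth}{\log L}-\frac1{2\pi\rho}\longrightarrow0\qquad\text{in probability.}
\]
\end{thm}

This is also a static statement: the proof shows that $\Vth$ is the conditional expectation of $v_0$ given the spectral curve. The number $2v_0$ is the mean number of loops around $f$ in the union of two independent matchings with the same weights. For uniform weights the corresponding count up to scale $L$ is $\pi^{-2}\log L$. So Gamma disorder thins the loops by the factor $\pi/\rho<1$ at every temperature. The simulations in \cite{DVP} show such a thinning.

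Theorem~\ref{thm:thermal} identifies $\pi/\rho$ with the ratio $T/T_c=1-\tau$ of the physics literature. To compare Theorem~\ref{thm:rough} with \eqref{eq:RG}, multiply its constant by $2(2\pi)^2$. The result is
\[
\tfrac12\big(1-(1-\tau)^2\big)^2=2\tau^2-2\tau^3+\tfrac12\tau^4,
\]
which agrees with both predicted orders.

\begin{rmk}\label{rmk:open}
We fall short of the full prediction in three ways.
\begin{enumerate}
\item Theorem~\ref{thm:rough} is a lower bound. We expect equality. Our exact formula for $\Venv$ is a sum of nonnegative terms, and we have not bounded the terms that we discard.
\item It compares one face at two times, whereas the classical prediction compares two faces at one time. Our $\Venv$ is the sum of the mean square spatial fluctuation within a period and the variance over time of the spatial average. We expect the second term to be negligible, but do not prove this.
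\item The weights are periodic. We do not transfer the results to the Aztec diamond.
\end{enumerate}
\end{rmk}

\subsection{Gamma weights in action-angle variables}

Up to gauge, periodic weights are determined by three pieces of data: the weights of the zigzag paths, the areas $I=(I_j)_{j\in\Lambda}$ of the holes in the amoeba of the spectral curve, and a point $t$ of the real Jacobian. Put
\[
H_i=\sum_{j=1}^L(a_{i,j}+b_{i,j}),\qquad \cH=\sum_{i=1}^LH_i,\qquad \ell=\sum_{i=1}^L\log H_i .
\]

\begin{thm}\label{thm:law}
Condition on the zigzag weights and on the ratios $H_i/H_1$. Then $\cH$ is a function of $I$, and $(I,t)$ has density proportional to $e^{-\cH(I)}$ on $(0,\infty)^\Lambda\times(\R/\Z)^\Lambda$. Moreover
\[
\frac{\partial\cH}{\partial I_j}=\frac{\cH}{L}\,M(j),
\]
where $M$ is the positive harmonic function defined in \eqref{eq:martin}.
\end{thm}

In particular $t$ is uniform. Since a positive harmonic function varies slowly, nearby hole areas behave like independent exponential variables with a common mean.

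\subsection{Outline of proofs and rest of the paper}

Section~\ref{sec:prelim} collects the spectral theory and an elementary Harnack inequality. Section~\ref{sec:law} proves Theorem~\ref{thm:law} and shows that shuffling equidistributes on the Jacobian. Time averages are then integrals over $t$, which Section~\ref{sec:exact} evaluates. We find that $\Vth$ is a diagonal value of a Green's function $G$, and that $\Venv$ is a sum over pairs of holes of a nonnegative kernel times a squared increment of $G$.

Section~\ref{sec:areas} shows that the hole areas are evenly spread. In Section~\ref{sec:asymp} this forces the surface tension to be nearly quadratic at every mesoscopic scale. The kernel then decays like the inverse fourth power of the distance. One logarithm in Theorem~\ref{thm:rough} comes from the distance between the two holes, and the other from their distance to $s$.

\section{Preliminaries on Harnack curves, Fock's weights, and harmonic functions}\label{sec:prelim}

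\subsection{The spectral curve}

Put Kasteleyn signs $-1$ on the edges $\bb_{i,j}\ww_{i-1,j+1}$. Let $S$ be the $L\times L$ cyclic shift with $S^L=w$, and let $\Phi_i=\diag(a_{i,\cdot})+S\diag(b_{i,\cdot})$. Up to a monomial factor and the sign of $z$, the characteristic polynomial is
\[
P(z,w)=(1-w)^L\det\Big(1-z\prod_i\Phi_i(1-S)^{-1}\Big).
\]
As $w\to1$, the matrix $(1-w)(1-S)^{-1}$ tends to the all-ones matrix. So the curve $\Sigma=\{P=0\}\subset\P^1\times\P^1$ passes through $u_*=(0,1)$, and near this point
\begin{equation}\label{eq:ustar}
z=e^{-\ell}(1-w)^L\,(1+O(1-w)).
\end{equation}
Let $B=(\log|z|,\log|w|)$. The Ronkin function $R(B)$ is the average of $\log|P|$ over the torus with these radii, and $\sigma$ is its Legendre transform. We use four known facts.

\smallskip\noindent\textbf{(F1)} \cite{KOS,MR} The curve is Harnack. If it is smooth, it has genus $g=|\Lambda|$, and its real locus consists of an outer component $A_0$ and ovals $A_j$, $j\in\Lambda$. These bound a planar half $\Omega$ of $\Sigma$, and we orient them as its boundary. The map $B$ is a diffeomorphism from $\Omega$ onto the interior of the amoeba, and $A_j$ bounds a convex hole of area $I_j$.

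The map $x=\nabla R(B)$ is a diffeomorphism from $\Omega$ onto $\NP^\circ\setminus\Lambda$, and it collapses $A_j$ to $j$. Up to signs and constants, $\pi x_1=\arg w$ and $\pi x_2=\arg z$. In the sense of Alexandrov,
\begin{equation}\label{eq:MA}
\det D^2\sigma=\pi^2+\sum_{j\in\Lambda}I_j\delta_j .
\end{equation}

Each zigzag path has an \emph{angle}, which is a point of $A_0$ where $z$ or $w$ is $0$ or $\infty$. The angles cut $A_0$ into arcs, and on each arc $x$ equals a lattice point of $\partial\NP$. Vertical paths correspond to the sides $x_1\in\{0,L\}$ and horizontal paths to the other two sides. On each side $\sigma$ is piecewise linear, with slopes given by the logarithms of the zigzag weights. For our weights, the $L$ zigzag paths made of edges of weight $1$ all have angle $u_*$, and $\sigma=0$ on the side $x_1=0$.

\smallskip
Let $\omega=(\omega_j)_{j\in\Lambda}$ be the holomorphic differentials with $\oint_{A_i}\omega_j=\delta_{ij}$. Let $\theta$ be the Riemann theta function, $F=\log\theta$, and $E(u,v)\sim v-u$ the prime form. Put $\cB=d_ud_v\log E$. Points of $\Sigma$ are identified with their Abel images, based at a fixed $u_0\in A_0$.

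\smallskip\noindent\textbf{(F2)} \cite{KO,Ola,Fock}, \cite[Theorem 7.3]{GK}, \cite[Sections 4.3 and 5.2]{BCdT} Fix the zigzag weights. Gauge classes of weights with a smooth curve are in real-analytic bijection with pairs $(I,t)\in(0,\infty)^\Lambda\times(\R/\Z)^\Lambda$, and the curve depends only on $I$. Up to gauge and a magnetic field independent of $t$, the Kasteleyn matrix is
\begin{equation}\label{eq:fock}
K_{\ww\bb}=\frac{E(p,q)}{\theta(t+d(f))\,\theta(t+d(f'))}.
\end{equation}
Here $f,f'$ are the faces adjacent to the edge, and $p,q$ are the angles of the two zigzag paths through it. The divisors $d(\cdot)$ satisfy $d(\bb)=d(f)+p=d(f')+q$ and $d(\ww)=d(f)-q$. Parallel paths may have equal angles. A spider move preserves this form, with the same $\Sigma$, angles and $t$, and with the same $d$ at the faces that are not renewed.

\smallskip
In particular, weights with a singular curve form a proper algebraic subset of our parameter space, so $\Sigma$ is almost surely smooth. For a divisor $D$ put $e_D(u)=\prod_pE(p,u)^{D(p)}$, and let
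\[
\Psi_\ww(u)=\theta(t+d(\ww)+u)\,e_{d(\ww)}(u),\qquad
\Psi^*_\bb(u)=\theta(t+d(\bb)-u)/e_{d(\bb)}(u).
\]

\smallskip\noindent\textbf{(F3)} \cite[Sections 3.5 and 4.4]{BCdT} The Gibbs measure of slope $s\in\Lambda$ is determinantal, with
$K^{-1}_{\bb\ww}=\frac1{2\pi i}\oint\Psi^*_\bb\Psi_\ww$.
The contour is symmetric under conjugation. It crosses $A_s$ once, and it crosses $A_0$ once, outside the arc containing the poles of the integrand. Replacing $A_s$ by a point on an arc of $A_0$ gives the corresponding frozen phase.

\smallskip\noindent\textbf{(F4)} \cite{GK} Gauge classes of logarithmic weights form a vector space with a constant Poisson bracket. Its symplectic leaves are the affine subspaces on which the zigzag weights are fixed. The Hamiltonian flow of the logarithm of a face weight increases the logarithmic weights of the four edges of that face at the same constant rate.

\smallskip
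We also need some classical facts from \cite{Fay}; see also \cite[Section 2]{BCdT}. For real $t$ we have $\theta(t)>0$. The function $u\mapsto\theta(t-u)$ has one zero $y_j$ on each $A_j$, $j\in\Lambda$, and no other zeros. The map $t\mapsto(y_j)$ inverts the Abel map up to a translation. It therefore carries the uniform measure to the measure $\det[\omega_i(y_j)]$ on $\prod_jA_j$. Next,
\begin{equation}\label{eq:fay2}
\frac{\theta(t+u-v)\,\theta(t-u+v)}{\theta(t)^2E(u,v)^2}=\cB(u,v)+\omega(u)\cdot D^2F(t)\,\omega(v).
\end{equation}
Finally, in the notation of \eqref{eq:fock}, the trisecant identity reads
\begin{equation}\label{eq:fay1}
K_{\ww\bb}\Psi_\ww(u)\Psi^*_\bb(v)=T_{f'}(u,v)-T_f(u,v),\qquad
T_f(u,v)=\frac{\theta(t+d(f)+u-v)}{\theta(t+d(f))\,E(u,v)}\,\frac{e_{d(f)}(u)}{e_{d(f)}(v)}.
\end{equation}

\subsection{Harmonic functions}

We say that something holds on a set $D\subset\NP^\circ$ if it holds on $x^{-1}(D)$. The coordinates of $B$ and $\pi x$ are harmonic conjugates. So the Dirichlet energy on $\Omega$ is
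\[
\cE(\phi)=\int_\Omega|\nabla\phi|^2=\int\bC\nabla_x\phi\cdot\nabla_x\phi\,dx=\int\bC^*\nabla_B\phi\cdot\nabla_B\phi\,dB,
\]
where $\bC=\pi^{-1}\cof D^2\sigma$ and $\bC^*=\pi\cof D^2R$. Both matrices have determinant $1$ on $\Omega$. The distributional Hessians of $\sigma$ on $\NP^\circ$ and of $R$ have no singular part.

A harmonic function on $\Omega$ has \emph{type D} if it is constant with zero flux on each $A_j$, $j\in\Lambda$. It has \emph{type N} if its normal derivative vanishes on these ovals. For example, $x_1,x_2$ have type D and $B_1,B_2$ have type N. Both types obey the maximum principle. For smooth compactly supported $\psi$, Green's identity gives
\begin{equation}\label{eq:weak}
\int\phi\,\bC:D^2\psi\,dx=0\quad\text{(type D)},\qquad
\int\phi\,\bC^*:D^2\psi\,dB=0\quad\text{(type N)},
\end{equation}
and for either type
\begin{equation}\label{eq:cacc}
\cE(\psi(x)\,\phi)=\int_\Omega\phi^2\,|\nabla\psi(x)|^2 .
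\end{equation}

Let $G(u,v)$ be the Green's function of type D, with a unit source and with zero boundary values on $A_0$. We write $j$ for any point of $A_j$. Then $\operatorname{Im}\int_{u_0}^u\omega_j=\pm G(u,j)$, so the period matrix is $(2iG(j,k))_{j,k\in\Lambda}$. By \eqref{eq:ustar}, $w-1$ is a local coordinate at $u_*$, and $\pi x_1=|\arg w|$ nearby. Hence
\begin{equation}\label{eq:martin}
M(v)=\lim_{u\to u_*}\frac{G(u,v)}{\pi x_1(u)}
\end{equation}
exists, and it is a positive function of type D.

Let $\cN(u,v)$ be the symmetric Neumann function of $\Omega$, with $\Delta_u\cN=\pi\delta_v$ and with a sink at $u_0$. We use it only modulo functions of one variable. On the real locus $d_ud_v\cN=\cB$. Indeed, for real $v$ the differential $\cB(\cdot,v)$ is real on the real locus and has no periods on the ovals. So the real part of its primitive is the Neumann function of a dipole at $v$.

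The next lemma is the classical length--area argument. In two dimensions it replaces the Harnack inequality of Caffarelli and Guti\'errez \cite{CG}.

\begin{lemma}\label{lem:harnack}
Let $D\Subset\NP^\circ$ be a disc of radius $r$ with $\int_D\Delta\sigma\le Kr^2$.
\begin{enumerate}
\item[(a)] Suppose that $\phi\ge b$ on one connected subset of $\frac12D$ and $\phi\le a<b$ on another, and that both have diameter at least $r/8$ in the $x$-plane. Then $(b-a)^2\le CK\,\cE(\phi;D)$.
\item[(b)] A positive function of either type on $D$ satisfies $\sup\phi\le e^{CK}\inf\phi$ on $\frac18D$.
\item[(c)] If $x(v)$ is the center of $D$, then $G(\cdot,v)$ and $\cN(\cdot,v)$ have oscillation at most $CK$ on $\frac14D\setminus\frac18D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\det\bC=1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:W11}
\int_D|\nabla_x\phi|\,dx\le\Big(\int_D\tr\bC\,dx\Big)^{1/2}\cE(\phi;D)^{1/2}.
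\end{equation}
For (a), let $m$ be the mean of $\phi$ on $D$. By symmetry assume $b-m\ge(b-a)/2$. The first set projects onto an interval of length at least $r/16$ on one of the axes. Consider the chords of $D$ over this interval. On almost every one, $b-m$ is at most the integral of $|\nabla_x\phi|$ plus the average of $|\phi-m|$. Integrating over the chords and using the Poincar\'e inequality gives $(b-a)r\le C\int_D|\nabla_x\phi|\,dx$. Now apply \eqref{eq:W11}.

For (b), testing the equation with $\psi^2/\phi$ gives $\cE(\log\phi;\frac12D)\le CK$. By the maximum principle, the superlevel and sublevel sets through points of $\frac18D$ reach the boundary of $\frac14D$. Apply (a) on $\frac12D$.

For (c), let $a<b$ be the extreme values on the annulus. The function truncated at these levels has energy at most $\pi(b-a)$. One of the sets $\{\phi\ge b\}$, $\{\phi\le a\}$ joins the annulus to the pole, and the other joins it to the boundary of $\frac12D$. Apply (a) to the truncation.
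\end{proof}

\section{The law of the spectral data and its evolution under shuffling}\label{sec:law}

Throughout, $\pm$ denotes a sign which does not depend on the holes or edges involved. Define
\[
\xi_s(t)=\frac1\pi\sum_{j\in\Lambda}G(s,j)\,\partial_jF(t).
\]
Letting $v\to u$ in \eqref{eq:fay1} gives
\[
K_{\ww\bb}\Psi_\ww\Psi^*_\bb=d\log\frac{E(q,u)}{E(p,u)}+\omega\cdot\big(\nabla F(t+d(f))-\nabla F(t+d(f'))\big).
\]
Integrate over a symmetric cycle through $A_s$ and the arc of $A_0$ where $x=(0,0)$. By (F3), the edge probabilities in the phase $s$ and in the frozen phase $(0,0)$ satisfy
\begin{equation}\label{eq:edge}
\P_s(e)-\P_0(e)=c(q)-c(p)\pm\big(\xi_s(t+d(f))-\xi_s(t+d(f'))\big).
\end{equation}
The numbers $c(\cdot)$ and $\P_0(e)$ do not depend on $t$. This local formula is due to \cite{BCdT}.

\subsection{Action-angle variables}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
\emph{Variation of the curve.} Move within a symplectic leaf, normalizing $P(0,0)=1$, and denote derivatives by a dot. Only the coefficients of $P$ indexed by $\Lambda$ change. So $\eta=(\log z)^{\boldsymbol\cdot}\,d\log w$ is a holomorphic differential, where the derivative is taken at fixed $w$. Since $I_j=\pm\oint_{A_j}B_1\,dB_2$, we have $\eta=\pm\sum_j\dot I_j\omega_j$.

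Differentiate the integral defining $R$ and take residues in $z$. This expresses $2\pi i\,\dot\sigma(s)$ as a period of $\eta$, and gives
\begin{equation}\label{eq:dsigma}
\dot\sigma(s)=\pm\frac1\pi\sum_jG(s,j)\dot I_j .
\end{equation}
By \eqref{eq:ustar}, $\ell$ is a function of the curve and $\eta=-\dot\ell\,d\log w$ at $u_*$. Taking imaginary parts of primitives gives
\begin{equation}\label{eq:dell}
\partial\ell/\partial I_j=\pm M(j).
\end{equation}

\emph{The Liouville measure.} With our normalization, the derivative of $-\sigma(s)$ with respect to the logarithmic weight of $e$ is $\P_s(e)-\P_0(e)$ \cite{KOS}. In \eqref{eq:edge}, the terms $c(q)-c(p)$ add up to a combination of differentials of logarithmic zigzag weights, which vanishes on the leaf. The other terms add up to $\pm\sum_f\xi_s(t+d(f))\,d\log X_f$, where $X_f$ is the face weight.

By (F4), the Hamiltonian flow of $\sigma(s)$ therefore changes the logarithmic weight of $e$ at a rate proportional to $\xi_s(t+d(f))+\xi_s(t+d(f'))$. By \eqref{eq:fock}, this flow is a constant times $\sum_jG(s,j)\partial_{t_j}$. The matrix $G$ is invertible, so \eqref{eq:dsigma} shows that the Hamiltonian vector field of $I_j$ is a constant times $\partial_{t_j}$. The Liouville measure is thus a multiple of $dI\,dt$. It is also a multiple of Lebesgue measure on the leaf, because the bracket is constant.

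\emph{The Gamma density.} The variables $(\log a,\log b)$ map linearly onto the gauge classes in which the $L$ distinguished zigzag weights equal $1$. The kernel consists of the rescalings of the columns by factors with product $1$, and the numbers $\log(H_i/H_1)$ are affine coordinates along it. In logarithmic variables the density of the weights is proportional to
\[
\Big(\prod a_{i,j}\Big)^\alpha\Big(\prod b_{i,j}\Big)^\beta e^{-\cH}.
\]
The two products are functions of the horizontal zigzag weights. Also $\cH$ equals $e^{\ell/L}$ times a function of the ratios $H_i/H_1$. This gives the stated density, and $\partial_{I_j}\cH=\pm\cH M(j)/L$ by \eqref{eq:dell}. The sign is $+$ because the density is integrable.
\end{proof}

\subsection{Equidistribution of shuffling}

Let $\Xi$ be the bounded function of type D which equals $x_1x_2$ on each arc of $A_0$.

\begin{prop}\label{prop:ergodic}
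After $2L$ steps of shuffling, the weights are given by \eqref{eq:fock} with $t$ replaced by $t+\nu$, where $\nu_j=\pm\frac2L\Xi(j)$. Almost surely $k\cdot\nu\notin\Z$ for every nonzero $k\in\Z^\Lambda$.
\end{prop}

\begin{proof}
When a face is renewed, the four zigzag paths around it pass over it. Its divisor changes by the two vertical angles minus the two horizontal ones, up to a fixed sign. In $2L$ steps each face is renewed $L$ times, and the paths return to their initial arrangement. So every $d(f)$ changes by the sum of all vertical angles minus the sum of all horizontal angles, up to sign.

The restriction of $\omega_j$ to $A_0$ is, up to sign, harmonic measure of type D seen from $j$. Hence $\pm\nu$ is the harmonic extension of the step function on $A_0$ which rises by $1$ at horizontal angles and falls by $1$ at vertical ones. This step function is $x_1+x_2-2x_1x_2/L$. The coordinates $x_1,x_2$ have type D and are integers on $\Lambda$, which proves the first claim.

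The function $k\cdot\Xi=\sum_jk_j\Xi(j)$ is real-analytic on the set of weights with a smooth curve, and this set is connected by (F2). It suffices to show that the function is not constant when $k\ne0$. We do this in a tropical limit.

Let $\sigma_0$ be a convex piecewise linear function on $\NP$ which vanishes on the side $x_1=0$. Assume that its vertices are lattice points and include $\Lambda$, and that its interior edges are primitive. By (F2) there is a curve in our family with boundary values $n\sigma_0$ and hole areas $n^2|\partial\sigma_0(j)|$. The comparison principle and Alexandrov's estimate \cite{Fig} give $\sigma=n\sigma_0+O(1)$ as $n\to\infty$. The coefficients of $P$ are then at most $e^{-n\sigma_0(j)+O(1)}$, with equality at the vertices.

So along the tropical segment dual to an interior edge $e$, two monomials dominate and $\Omega$ contains a long strip. On this strip $\Xi$ is asymptotically the linear interpolation of its two boundary values. The measures $\bC/n$ converge to $\pi^{-1}\cof D^2\sigma_0$, and the strips carry all of the limiting mass. By \eqref{eq:weak}, $\Xi$ converges to the solution of Kirchhoff's equations on the edge graph of $\sigma_0$, with boundary values $x_1x_2$. The conductance of $e$ is the jump of $\nabla\sigma_0$ across $e$, divided by the length of $e$. If $k\cdot\Xi$ is constant, it takes the same value for all these networks.

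Now let $\sigma_0$ be the convex envelope of the values $0$ at lattice points with $j_1=0$, and
\[
Nj_1^2+j_2^2+\epsilon1_{\{j_1\ge m_1,\ j_2\ge m_2\}}
\]
at the others. Here $N$ is large, $\epsilon$ is small, $2\le m_1\le L$ and $1\le m_2\le L$. At $\epsilon=0$ the region $x_1\ge1$ is divided into unit squares. Vertical edges have conductance $2N+O(1)$ and all others $O(1)$, so $\Xi\to x_1x_2$ as $N\to\infty$. Write $\square\phi$ for the mixed difference of $\phi$ on the unit square with top right corner $m$. Fix $N$ so large that $\square\Xi\ne0$ for every $m$.

For $\epsilon\neq0$ this square is cut by a diagonal, which depends on the sign of $\epsilon$. For each choice of diagonal the Dirichlet form of the network is affine in $\epsilon$, and the two forms differ by $\pm\epsilon(\square\phi)^2$. Let $W$ be the potential of the charges $k$ at $\epsilon=0$, with zero boundary values. The left and right derivatives of $k\cdot\Xi$ at $\epsilon=0$ differ by $\pm\square W\,\square\Xi$. So constancy forces $\square W=0$ for every $m$. Since $W$ vanishes on the sides $x_2=0$ and $x_1=L$, it vanishes everywhere, and $k=0$.
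\end{proof}

\section{Exact formulas for the two variances}\label{sec:exact}

In this section the curve is fixed, and $\E_t$ is the average over uniform $t$.

\subsection{The thermal variance}

\begin{prop}\label{prop:thermal}
In the phase $s$,
\[
v_0=\frac{G(s,s)}\pi+\frac1{\pi^2}\sum_{j,k}G(s,j)G(s,k)\,\partial_j\partial_kF(t+d(f)).
\]
In particular $\E_tv_0=G(s,s)/\pi$.
\end{prop}

\begin{proof}
The face $f$ lies on a vertical dual path which crosses only the $a$ and $b$ edges of one column. All these edges have their black endpoints on the same side. Let $N_+$ count the dimers crossed between $f$ and $f_k$, and $N_-$ those crossed between $f_{-k}$ and $f$.

If $\bb$ and $\ww$ are endpoints of such edges, the arc containing the poles of $\Psi^*_\bb\Psi_\ww$ avoids $u_*$ and the two arcs next to it. So in (F3) we may use the cycle
\[
\Gamma_B=\Sigma\cap\{|w|=e^{B_2},\ |z|<e^{B_1}\},
\]
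for any $B$ inside the hole $s$ with $B_2\ne0$. It is homologous to the $B$-cycle of this hole. Choose two such cycles $\Gamma,\Gamma'$ with different values of $B_2$; they are disjoint. For distinct edges,
\[
\Cov(1_{\ww\bb},1_{\ww'\bb'})=-K_{\ww\bb}K_{\ww'\bb'}K^{-1}_{\bb\ww'}K^{-1}_{\bb'\ww}.
\]
Summing and telescoping with \eqref{eq:fay1} gives
\[
\Cov(N_+,N_-)=\frac1{4\pi^2}\oint_\Gamma\oint_{\Gamma'}(T_{f_k}-T_f)(u,v)\,(T_f-T_{f_{-k}})(v,u).
\]
By periodicity, $T_{f_k}(u,v)/T_f(u,v)$ and $T_{f_{-k}}(v,u)/T_f(v,u)$ both equal $(w(u)/w(v))^{\pm k}$. Order the two cycles so that this tends to zero. The limit of the covariance is then $-\frac1{4\pi^2}\oint\oint T_f(u,v)T_f(v,u)$, which we evaluate by \eqref{eq:fay2}. The $B$-period of $\cB$ is $2\pi i\,\omega_s$, and that of $\omega_j$ is $2iG(s,j)$. So the covariance tends to minus the right side of the proposition; call this right side $v$.

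Let $V(k)=\Var(h(f_k)-h(f))$. By periodicity we have shown that $V(2k)-2V(k)\to-2v$. In a gas phase $V$ is bounded \cite{KOS}, so $V(k)\to2v$.
\end{proof}

\subsection{The variance of the mean height}

For distinct $i,j\in\Lambda\cup\{0\}$ define
\begin{equation}\label{eq:Theta}
\Theta_{ij}=\oint_{A_i}\oint_{A_j}d_u\cN\,d_v\cN=-\oint_{A_i}\oint_{A_j}\cN\,d_ud_v\cN .
\end{equation}
This does not change if functions of one variable are added to $\cN$.

\begin{prop}\label{prop:Theta}
We have $\Theta_{ij}\ge0$. For $\gamma\in\R^\Lambda$, with $\gamma_0=0$,
\[
\E_t\Big(\sum_{j\in\Lambda}\gamma_j\,\partial_jF\Big)^2=\frac12\sum_{i\ne j}\Theta_{ij}(\gamma_i-\gamma_j)^2 .
\]
\end{prop}

\begin{proof}
For $v\in\Omega$, consider differentials in $u$ with simple poles of residue $1$ at $v$ and $-1$ at $u_0$. Let $\cC(u,v)=d_u\log\big(E(u,v)/E(u,u_0)\big)$ be the one with zero periods on all $A_j$, $j\in\Lambda$. The one which vanishes at all the points $y_j$ is
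\[
\cC_t(u,v)=\frac{\theta(t+u-v)\,\theta(t-u)}{\theta(t)\,\theta(t-v)}\,\frac{E(v,u_0)}{E(v,u)\,E(u,u_0)}.
\]
They differ by a holomorphic differential. By the Schur complement formula,
\[
\det[\cC_t(u_a,v_b)]_{a,b\le m}\;\det[\omega_i(y_j)]
=\det\begin{pmatrix}\cC(u_a,v_b)&\omega_i(u_a)\\ \cC(y_j,v_b)&\omega_i(y_j)\end{pmatrix}.
\]
Integrate each $y_j$ over $A_j$. The bottom rows become $(0\ \ \mathrm{Id})$, so
\begin{equation}\label{eq:avg}
\E_t\det[\cC_t(u_a,v_b)]=\det[\cC(u_a,v_b)].
\end{equation}

As $v\to u$, the difference $\cC_t(u,v)-\cC(u,v)$ tends to
\[
Y(u)=\omega(u)\cdot\nabla F(t)+d_u\log\theta(t-u),
\]
which is holomorphic in $\Omega$. The cases $m=1,2$ of \eqref{eq:avg} give $\E_tY=0$ and
\[
\E_t[Y(u)Y(v)]=\E_t[\cC_t(u,v)\cC_t(v,u)]-\cC(u,v)\cC(v,u)=-\cB(u,v)-\cC(u,v)\cC(v,u).
\]
The last step uses \eqref{eq:fay2} and $\E_tD^2F=0$.

Let $Y_j$ be the integral of $Y$ over a curve just inside $A_j$, for $j\in\Lambda\cup\{0\}$. By Cauchy's theorem $\sum_jY_j=0$. For $j\in\Lambda$, the difference $Y_j-\partial_jF(t)$ lies in $2\pi i\Z$, is continuous in $t$, and has mean zero. So $Y_j=\partial_jF$.

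Take $i\in\Lambda$ and $j\ne i$. The double period of $\cB$ vanishes. On $A_i\times A_j$, the form $\cC(u,v)$ differs from $d_u\cN$ by a form in $u$ alone with zero period. The form $\cC(v,u)$ differs from $d_v\cN$ by a form in $v$ alone. Neither difference contributes to the double integral, so $\E_t[Y_iY_j]=-\Theta_{ij}$. Together with $\sum_jY_j=0$, this proves the identity.

For positivity, fix $u_1\in A_i$ and $v_1\in A_j$, and normalize $\cN$ to vanish when $u=u_1$ or $v=v_1$. Averaging the two expressions in \eqref{eq:Theta},
\[
\Theta_{ij}=-\frac12\oint\oint\big(\cN\,\partial_u\partial_v\cN-\partial_u\cN\,\partial_v\cN\big)\,du\,dv .
\]
The integrand is a limit of positive multiples of $\det[\cN(u_a,v_b)]_{a,b=2,3}$, where $(u_1,u_2,u_3)$ and $(v_1,v_2,v_3)$ are in positive cyclic order.

No such determinant vanishes. Otherwise some nonzero $\phi=\sum_ac_a\cN(u_a,\cdot)$ with $\sum_ac_a=0$ takes the same value at $v_1,v_2,v_3$. On the real locus, $d\phi$ is a meromorphic differential with at most three simple poles, so it has at most $2g+1$ zeros. It has at least two zeros on each of the $g$ real components other than $A_i$. On $A_j$ it has at least three by Rolle's theorem, and hence four by parity. This makes $2g+2$, a contradiction.

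The determinants therefore have a constant sign, which cannot change when the domain is deformed. By Koebe's theorem $\Omega$ is conformally a circle domain, and the space of circle domains with labelled boundary circles is connected. So the sign is the same for all pairs $i\ne j$. Since $\E_t(\partial_jF)^2>0$, it is the sign which makes every $\Theta_{ij}\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
When $f$ is renewed, its new height is found by stepping to a neighbor in the old graph and stepping back in the new one. So $\delta_m$ is a sum of terms $\pm(\P_s(e)-\frac14)$. By \eqref{eq:edge} the terms involving $\xi_s$ telescope, and the others repeat every $2L$ steps. Hence
\[
\delta_m=c_sm\pm\big(\xi_s(t+d(f)+m\nu)-\xi_s(t+d(f))\big).
\]
By Proposition~\ref{prop:ergodic} and Weyl's theorem, time averages are averages over $t$. Propositions~\ref{prop:thermal} and~\ref{prop:Theta} give
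\begin{equation}\label{eq:exact}
\Vth=\frac{G(s,s)}\pi,\qquad
\Venv=\frac1{2\pi^2}\sum_{i\ne j}\Theta_{ij}\big(G(s,i)-G(s,j)\big)^2 .
\qedhere
\end{equation}
\end{proof}

\section{Equidistribution of the hole areas}\label{sec:areas}

Constants may now depend on $\alpha,\beta,\kappa$. Let $U'=[\kappa L/2,(1-\kappa/2)L]^2$. Partition $\Z^2$ into square \emph{tiles} of side $r_0=\lceil\log^2L\rceil$. The \emph{mass} of a set $J\subset\Lambda$ is $\sum_{j\in J}I_j$. Call $s\in\Lambda\cap U$ \emph{$K$-regular} if
\[
\int_{D(s,r)}\Delta\sigma\le Kr^2\qquad\text{for all }1\le r\le\kappa L/2 .
\]
We will use the elementary fact that the oscillation of the gradient of a convex function on $D(z,r)$ is at most $Cr^{-1}$ times the integral of its Laplacian over $D(z,2r)$.

By convexity, $\sigma$ lies between $-R(0)$ and its largest corner value. So $|\sigma|\le\sum(|\log a_{i,j}|+|\log b_{i,j}|)+CL^2$. For a suitable $C_0$, the event
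\[
\mathcal G=\{\,|\sigma|\le C_0L^2,\ \cH\le C_0L^2\,\}
\]
thus has probability tending to $1$.

\begin{prop}\label{prop:areas}
There are $c,C>0$ such that for every fixed $K$, with probability tending to $1$:
\begin{enumerate}
\item[(a)] all but $CL^2/K$ points of $\Lambda\cap U$ are $K$-regular;
\item[(b)] every tile in $U'$ has mass at least $cr_0^2$;
\item[(c)] for every $K$-regular $s$, the tiles in $D(s,2r_1)$ have equal masses up to a factor $1+o(1)$, uniformly.
\end{enumerate}
Moreover $\P(\mathcal G,\ I_s\le\epsilon)\le C\epsilon$ for each $s\in\Lambda\cap U$ and $\epsilon>0$.
\end{prop}

We first prove two deterministic lemmas.

\begin{lemma}\label{lem:macro}
Suppose $|\sigma|\le C_1L^2$. Then $M\le C/L$ on $U'$. For $s\in\Lambda$ and any set $D\subset U'$ of area at least $c_1L^2$, we have $\inf_DG(s,\cdot)\le C$. Here $C$ also depends on $C_1$ and $c_1$.
\end{lemma}

\begin{proof}
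The function $x_1(L-x_1)$ is nonnegative, is constant with zero flux on the ovals, and has Laplacian $-2|\nabla x_1|^2$. Therefore
\[
x_1(u)\big(L-x_1(u)\big)\ge2\int G(u,\cdot)\,\bC_{11}\,dx .
\]
Dividing by $x_1(u)$ and letting $u\to u_*$ gives $L\ge2\pi\int M\,\bC_{11}\,dx$. By convexity, $\int\Delta\sigma\le CL^2$ over a macroscopic neighborhood of $U'$. Since $\bC_{11}\bC_{22}\ge1$,
\[
\int_D\bC_{11}\ge|D|^2\Big/\int_D\bC_{22}\ge cL^2 .
\]
This bounds the infima of $G(s,\cdot)$ and of $LM$ over $D$. A bounded chain of applications of Lemma~\ref{lem:harnack}(b) bounds $LM$ on all of $U'$.
\end{proof}

\begin{lemma}\label{lem:modify}
Fix the zigzag weights. Suppose that $I$ and $I'$ agree outside $J$, and that both give $J$ mass at most $m$. Then $|\sigma_I-\sigma_{I'}|\le CL\sqrt m$.
\end{lemma}

\begin{proof}
Let $\zeta$ be the convex solution of $\det D^2\zeta=\sum_{j\in J}I_j\delta_j$ with zero boundary values. Alexandrov's estimate gives $|\zeta|\le CL\sqrt m$. The Monge--Amp\`ere measure is superadditive, so \eqref{eq:MA} and the comparison principle give $\sigma_{I'}+\zeta\le\sigma_I$. Exchange the roles of $I$ and $I'$.
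\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:areas}]
On $\mathcal G$ we have $\int_{U'}\Delta\sigma\le CL^2$, and (a) follows from the Vitali covering lemma. For the rest, fix a set $J\subset U'$ of $n$ sites. Condition as in Theorem~\ref{thm:law}, and also on the areas outside $J$. The vector $I_J$ then has density proportional to $e^{-\cH}$. Write $|I_J|$ for the mass.

Suppose that some $I_J^*$ with $|I^*_J|\le n$ lies in $\mathcal G$. By the two lemmas, $\partial_j\log\cH=M(j)/L\le C/L^2$ throughout the simplex $|I_J|\le n$. So $\cH$ varies by at most $Cn$ on this simplex. Comparing volumes, for $\epsilon\le1$,
\[
\P(\mathcal G,\ |I_J|\le\epsilon n)\le(e^C\epsilon)^n .
\]
This proves (b) by a union bound. With $n=1$ it proves the last claim.

For (c), fix $s$ and let $J$ be the union of two tiles in $D(s,2r_1)$. Suppose that $s$ is $K$-regular for $I_J^*$. Then $|I_J^*|\le CK^2r_1^2$. By Lemma~\ref{lem:modify}, replacing $I^*_J$ by any $I_J$ of no larger mass changes $\sigma$ by at most $CKLr_1$. Testing against the Laplacian of a bump function, we see that the new $\sigma$ still satisfies
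\[
\int_{D(s,r)}\Delta\sigma\le CKr^2\qquad\text{for }\sqrt{Lr_1}\le r\le\kappa L/4 .
\]
This range contains of order $\log\log L$ dyadic scales. By Lemma~\ref{lem:harnack}(b), the oscillation of $M$ contracts by a fixed factor every three scales. So for some $\gamma=\gamma(K)\in(0,1)$ and all large $L$,
\begin{equation}\label{eq:ratio}
\max_JM\le(1+\eta)\min_JM,\qquad\eta=(\log L)^{-\gamma},
\end{equation}
throughout the simplex $|I_J|\le|I_J^*|$. If $|I_J|\le|I_J^*|/(1+\eta)$, then \eqref{eq:ratio} shows that $\cH$ is nondecreasing along the segment from $I_J$ to $I_J^*$.

Let $\mathsf{Bad}$ be the set of $I_J$ for which $s$ is $K$-regular and the masses of the two tiles differ by a factor greater than $1+\eta^{1/3}$. The law of $I_J$ is a mixture of uniform measures on the sets $S_y=\{\cH\le y\}$. Fix $y$ such that $\mathsf{Bad}\cap S_y$ is nonempty, and let $m$ be the supremum of the mass on this set. By the last paragraph, $S_y$ contains the simplex $|I_J|<m/(1+\eta)$.

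On the simplex $|I_J|\le m$, the fraction of the mass in one tile has the $\mathrm{Beta}(n/2,n/2)$ law. Therefore
\[
\frac{|\mathsf{Bad}\cap S_y|}{|S_y|}\le(1+\eta)^n\cdot2e^{-c\eta^{2/3}n}\le e^{-\log^2L}
\]
for large $L$, because $n\ge\log^4L$. A union bound over $s$ and the two tiles completes the proof.
\end{proof}

\section{Asymptotics of the variances}\label{sec:asymp}

The \emph{blow-up} of $\sigma$ at a point $z$ and scale $r$ is $r^{-2}\sigma(z+ry)$, minus a supporting affine function at $y=0$. This rescaling divides the hole areas by $r^2$. It leaves $\cE$, $G$, $\cN$ and $\Theta$ unchanged. We regard $\Theta$ as a measure on pairs of rescaled lattice points.

\subsection{Limits of blow-ups}

For a positive definite matrix $Q$, write $|y|_Q^2=y\cdot Qy$.

\begin{lemma}\label{lem:blowup}
Suppose that a sequence of blow-ups converges locally uniformly on $\R^2$ to $\frac12|y|_Q^2$, where $\det Q=\rho^2$.
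\begin{enumerate}
\item[(a)] Bounded sequences of functions of type D or N have locally uniformly convergent subsequences. The limits solve $Q^{-1}:D^2\phi=0$.
\item[(b)] Modulo functions of $y'$, and locally uniformly off the diagonal,
\[
G\to-\frac1{2\rho}\log|y-y'|_Q,\qquad \cN\to\frac\rho{2\pi}\log|y-y'|_Q .
\]
\item[(c)] Off the diagonal, $\Theta$ converges vaguely to
\[
\Theta_Q=\frac{(\rho^2-\pi^2)^2}{2\pi^2}\,\frac{dy\,dy'}{|y-y'|_Q^4}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By convexity $B\to Qy$ locally uniformly. Also $\bC\to\pi^{-1}\cof Q$ and $\bC^*\to\pi\cof Q^{-1}$ weakly as measures. So Lemma~\ref{lem:harnack} eventually applies on every fixed disc, with $K$ depending only on $Q$. This gives equicontinuity in the limit. We may then pass to the limit in \eqref{eq:weak}, which proves (a).

By Lemma~\ref{lem:harnack}(c), the two Green's functions have uniformly bounded oscillation on dyadic annuli around the pole. Their limits solve the equation in (a) and grow at most logarithmically at the pole and at infinity. So, up to constants, they are multiples of $\log|y-y'|_Q$. The multiples are determined by the integrals in \eqref{eq:weak} with $\psi=1$ near the pole, which equal $-1$ for $G$ and $\pi$ for $\cN$. This proves (b).

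For (c), let $\psi_1,\psi_2$ be smooth bumps of height $1$ and small radius $\eta$, centered at distinct points. For functions $W,W'$ of two variables put
\[
\mathcal J(W,W')=-\sum_{i,j}\psi_1(i)\psi_2(j)\oint_{A_i}\oint_{A_j}W\,d_ud_vW' .
\]
By Stokes' theorem in each variable, this is $\pm\int_{\Omega\times\Omega}d_ud_v(\psi_1\psi_2W)\wedge d_ud_vW'$. Suppose that $W$ and $W'$ have type N in each variable on the discs of radius $2\eta$. Apply the Cauchy--Schwarz inequality, and then \eqref{eq:cacc} in each variable. The cutoffs have bounded energy, so
\begin{equation}\label{eq:Jbound}
|\mathcal J(W,W')|\le C\sup|W|\,\sup|W'|,
\end{equation}
where $C$ does not depend on $\eta$ once we are far enough along the sequence.

Let $u_1,v_1$ lie over the two centers, and take
\[
W=\cN(u,v)-\cN(u_1,v)-\cN(u,v_1)+\cN(u_1,v_1).
\]
Then $\mathcal J(W,W)=\int\psi_1\psi_2\,d\Theta$. By (b), $W=W_0+O(\eta^3)+o(1)$, where
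\[
W_0=(B(u)-B(u_1))\cdot\mathbf n\,(B(v)-B(v_1))=O(\eta^2).
\]
Here $\mathbf n$ is the mixed Hessian of the limit of $\cN$ in the variables $B=Qy$, evaluated at the centers. Its determinant is $-(4\pi^2)^{-1}|y-y'|_Q^{-4}$. The function $W_0$ has type N in each variable. Since $\oint_{A_j}B_1\,dB_2=\pm I_j$,
\[
\mathcal J(W_0,W_0)=-2\det\mathbf n\,\sum_i\psi_1(i)I_i\,\sum_j\psi_2(j)I_j .
\]
Monge--Amp\`ere measures converge weakly, so \eqref{eq:MA} gives $\sum_i\psi(i)I_i\to(\rho^2-\pi^2)\int\psi$. With \eqref{eq:Jbound} we obtain
\[
\int\psi_1\psi_2\,d\Theta=\int\psi_1\psi_2\,d\Theta_Q+O(\eta^5)+o(1).
\]
The main term has order $\eta^4$ and $\Theta$ is positive. Letting $\eta\to0$ identifies every subsequential limit with $\Theta_Q$.
\end{proof}

From now on fix $K$. Consider any sequence of curves and slopes, with $L\to\infty$, such that
\begin{equation}\label{eq:hyp}
|\sigma|\le C_0L^2,\qquad s\text{ is $K$-regular},\qquad
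\text{Proposition~\ref{prop:areas}(c) holds at }s,\qquad I_s\ge(\log L)^{-1/2}.
\end{equation}
Regularity gives $\rho\le CK$, so we may pass to subsequences along which $\rho$ converges. By \eqref{eq:rho} and \eqref{eq:MA}, each tile in $D(s,2r_1)$ has mass $(\rho^2-\pi^2+o(1))r_0^2$. Call a scale $r$ \emph{admissible} if $\log^3L\le r\le L/\log^2L$.

\begin{lemma}\label{lem:flat}
Let $z\in D(s,r_1)$ and let $r$ be admissible. Suppose that $\int_{D(z,\lambda r)}\Delta\sigma=O(r^2)$ for each fixed $\lambda$. Then a subsequence of the blow-ups at $(z,r)$ converges to some $\frac12|y|_Q^2$ with $\det Q=\rho^2$.
\end{lemma}

\begin{proof}
The gradients are locally bounded, so a subsequence converges to a convex function on $\R^2$. Tiles shrink to points under the blow-up, so the limit solves $\det D^2\phi=\rho^2$. By J\"orgens' theorem it is quadratic; see \cite{Fig} for the statement for Alexandrov solutions.
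\end{proof}

In particular this applies with $z=s$ at all admissible scales.

\subsection{The Green's function on the diagonal}

\begin{lemma}\label{lem:diag}
Under \eqref{eq:hyp}, $G(s,s)=\big(\frac1{2\rho}+o(1)\big)\log L$.
\end{lemma}

\begin{proof}
Follow $G(s,\cdot)$ along a ray from $s$. By Lemmas~\ref{lem:flat} and~\ref{lem:blowup}(b), it drops by $\frac{\log2}{2\rho}+o(1)$ between distances $r$ and $2r$, uniformly over admissible $r$. There are $O(\log\log L)$ other dyadic scales between $1$ and $\kappa L/16$, and each contributes $O(K)$ by Lemma~\ref{lem:harnack}(c). At distance $\kappa L/16$ the function is bounded, by Lemmas~\ref{lem:macro} and~\ref{lem:harnack}(c).

It remains to bound $b=G(s,s)-m$, where $m$ is the maximum of $G(s,\cdot)$ on the circle $|x-s|=1$. The function $\phi=(G(s,\cdot)-m)_+$ is supported in $D(s,1)$ and has energy $b$. View it as a function of $B$, equal to $b$ on the hole $s$. The isoperimetric inequality gives $\int|\nabla_B\phi|\,dB\ge b\sqrt{4\pi I_s}$. Over the support of $\phi$ we have $\int\tr\bC^*dB\le\pi\int_{D(s,1)}\Delta\sigma\le\pi K$. So the analogue of \eqref{eq:W11} gives $\int|\nabla_B\phi|\,dB\le\sqrt{\pi Kb}$. Hence $b\le K/(4I_s)=o(\log L)$.
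\end{proof}

\subsection{The contribution of a pair of scales}

\begin{lemma}\label{lem:twoscale}
Under \eqref{eq:hyp}, uniformly over admissible $r,r'$ with $r'\le r/\log L$,
\[
\sum_{r\le|i-s|<2r}\ \sum_{r'\le|i-j|<2r'}\Theta_{ij}\big(G(s,i)-G(s,j)\big)^2
\ \ge\ \frac{\log^22}4\Big(1-\frac{\pi^2}{\rho^2}\Big)^2-o(1).
\]
\end{lemma}

\begin{proof}
It suffices to work along a subsequence. Blow up at $(s,r)$, so that $\sigma\to\frac12|y|_Q^2$. Modulo constants, $G=G(s,\cdot)$ converges to $G_\infty=-\frac1{2\rho}\log|y|_Q$. Its energy is bounded on compact sets avoiding $0$, by \eqref{eq:cacc}. Let $\mathcal R=\{1<|y|<2\}$ and $\epsilon=r'/r\to0$.

\emph{The Hessian is $Q$ at most places at scale $\epsilon$.} For large $N$, let $\mathcal Z\subset\mathcal R$ be the set of $z$ such that
\[
\int_{D(z,\lambda)}\Delta\sigma\le N\lambda^2\ \text{ for all }\lambda\le\tfrac12,
\qquad \cE(G;D(z,100\epsilon))\le N\epsilon^2 .
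\]
By the maximal inequality and Markov's inequality, $|\mathcal R\setminus\mathcal Z|=O(1/N)$. Let $Q_z$ be the average of $D^2\sigma$ against a smooth bump at $z$ of scale $\epsilon$, positive on $D(z,10\epsilon)$. Lemma~\ref{lem:flat} applies at points of $\mathcal Z$, so $\det Q_z\to\rho^2$ uniformly there. As $N$ is arbitrary, this convergence holds in measure on $\mathcal R$.

Now $\int_{\mathcal R}\tr(Q^{-1}Q_z)\,dz\to2|\mathcal R|$, while
\[
\tr(Q^{-1}Q_z)\ge\frac2\rho\sqrt{\det Q_z},
\]
with equality only for multiples of $Q$. It follows that $Q_z\to Q$ in measure and in $L^1(\mathcal R)$. After removing a set of measure $o(1)$ from $\mathcal Z$, the blow-ups at $(z,\epsilon)$ converge to $\frac12|y|_Q^2$ uniformly over $z\in\mathcal Z$.

\emph{A local lower bound.} Fix a smooth probability density $\varphi$ supported in the unit disc, and put
\[
\cF(\phi,\psi)=\iint_{1\le|y-y'|<2}\varphi(y)\,\big(\phi(y)-\phi(y')\big)\big(\psi(y)-\psi(y')\big)\,\Theta_Q(dy,dy').
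\]
Let $g_z(y)=\epsilon^{-1}G(z+\epsilon y)$ and $l_z(y)=\nabla G_\infty(z)\cdot y$. Let $\cF_z$ be defined like $\cF(g_z,g_z)$, but with the measure $\Theta$ of the blow-up at $(z,\epsilon)$ in place of $\Theta_Q$. If $0\le\zeta\le1$ is smooth and compactly supported in $\mathcal R$, then for large $L$ the sum in the lemma is at least $\int\zeta\,\cF_z\,dz$.

For $z\in\mathcal Z$, the energy of $g_z$ on $D(0,100)$ is at most $N$. By Lemma~\ref{lem:harnack}(a) and the maximum principle, $g_z$ has bounded oscillation on $D(0,10)$. So parts (a) and (c) of Lemma~\ref{lem:blowup} give, uniformly over $z\in\mathcal Z$,
\begin{equation}\label{eq:local}
\cF_z=\cF(g_z,g_z)+o(1)\ge2\cF(g_z,l_z)-\cF(l_z,l_z)+o(1).
\end{equation}

\emph{Integration over $z$.} Off $\mathcal Z$ we use only $\cF_z\ge0$. By \eqref{eq:W11},
\[
|\cF(g_z,l_z)|\le C\int_{D(0,3)}|\nabla g_z|\le C(\tr Q_z)^{1/2}\,\cE(g_z;D(0,3))^{1/2}.
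\]
The last energy has bounded integral over $z$, and $Q_z\to Q$ in $L^1$. So the integral of $|\cF(g_z,l_z)|$ over $\mathcal R\setminus\mathcal Z$ is $O(N^{-1/2})+o(1)$. Next,
\[
\int\zeta(z)\,\cF(g_z,l_z)\,dz\longrightarrow\int\zeta(z)\,\cF(l_z,l_z)\,dz .
\]
To see this, move the difference quotients from $G$ onto the smooth function $\zeta\nabla G_\infty$, and use the uniform convergence of $G$. Integrate \eqref{eq:local}, and then let $N\to\infty$ and $\zeta\uparrow1$. The lower limit of the sum in the lemma is at least $\int_{\mathcal R}\cF(l_z,l_z)\,dz$.

It remains to evaluate this integral. Each integral below is invariant under dilations, so it may be computed on a $Q$-annulus:
\[
\int_{1\le|y|<2}\frac{(l\cdot y)^2}{|y|_Q^4}\,dy=\frac{\pi\log2}\rho\;l\cdot Q^{-1}l,
\qquad
\int_{\mathcal R}\nabla G_\infty\cdot Q^{-1}\nabla G_\infty=\frac{\pi\log2}{2\rho^3}.
\]
Multiplying the two constants by $(\rho^2-\pi^2)^2/(2\pi^2)$ gives the claim.
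\end{proof}

\subsection{Proof of Theorems~\ref{thm:rough} and~\ref{thm:thermal}}

\begin{proof}
Proposition~\ref{prop:areas}(b) and \eqref{eq:MA} give $\rho\ge\pi+c$ with probability tending to $1$. By the rest of that proposition, for fixed $K$ the conditions \eqref{eq:hyp} hold with probability at least $1-C/K-o(1)$. They imply $\rho\le CK$, so $\rho$ is tight. The preceding lemmas hold along every sequence satisfying \eqref{eq:hyp}, so their errors are uniform on this event.

Lemma~\ref{lem:diag} and the first formula in \eqref{eq:exact} give $\Vth=(\frac1{2\pi\rho}+o(1))\log L$.

There are $(\frac12+o(1))(\log L/\log2)^2$ pairs of admissible dyadic scales with $r'\le r/\log L$. They index disjoint sets of terms in the second formula in \eqref{eq:exact}, and all other terms are nonnegative. By Lemma~\ref{lem:twoscale},
\[
\Venv\ge\frac1{2\pi^2}\cdot\frac12\cdot\frac14\left[\Big(1-\frac{\pi^2}{\rho^2}\Big)^2-o(1)\right]\log^2L .
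\]
Letting $K\to\infty$ proves both theorems.
\end{proof}

\end{document}
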